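\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\nn}[1]{\lVert #1\rVert_{\cB}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\title{Oriented Hamilton cycles and sparse spanning subgraphs\\ in expanders of every degree}
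\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
H\"aggkvist and Thomason predicted that suitable expansion forces a digraph
to contain every orientation of a Hamilton cycle. Taylor confirmed this for
dense digraphs, and DeBiasio recently did so by their original method. We
prove it for spectral expanders of every degree, including constant degree:
a $d$-regular digraph whose second singular value $\lambda$ is at most a
small absolute constant times $d$ contains every orientation of a Hamilton
cycle.

This is one case of a theorem about all spanning subgraphs of bounded degree.
Let $H$ be an $n$-vertex oriented graph with maximum degree at most $\Delta$,
and let $\mu$ be the largest ratio of cycle rank to number of edges in a
subgraph of $H$. We show that $\lambda/d\leq(2n^{\mu})^{-C(\Delta)}$ forces a
copy of $H$. The exponent has the correct order. In particular, a constant
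spectral ratio suffices for all oriented trees, $2$-factors, subdivisions and
planar graphs of bounded degree in which the cycles, or the subdivided edges,
have at least logarithmic length. The proof uses no absorbers or sorting
networks. We pass to a locally sparse subdigraph and show, by a loop expansion,
that the number of embeddings is not zero.
\end{abstract}

\section{Introduction}

In their study of arbitrarily oriented Hamilton cycles in oriented graphs of
large semidegree, H\"aggkvist and Thomason~\cite{HT} identified expansion as
the property that matters, and suggested that their results should extend to
any suitably expanding digraph. For dense digraphs this has been carried out.
Kelly~\cite{Kelly} found the asymptotic semidegree threshold $\frac38n$,
Taylor~\cite{Taylor} extended the result to robust outexpanders of linear
semidegree, and DeBiasio~\cite{DeB} recovered Taylor's theorem from the original
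argument by proving that random sets inherit expansion. For sparser digraphs,
Lo and Patel~\cite{LP} found directed Hamilton cycles in robust outexpanders
with polynomially small parameters, and Montgomery~\cite{Mon} determined when
the binomial random digraph contains all orientations. In each of these
settings the degree grows with $n$.

Constant degree has been reached for the undirected Hamilton cycle.
Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy, and Sudakov~\cite{DMMPS}
proved that $(n,d,\lambda)$-graphs with $\lambda\leq d/C$ are Hamiltonian.
Their proof relies on rotations, which reverse parts of a path and so do not
preserve an orientation. The sorting networks of H\"aggkvist and Thomason do
apply to other spanning structures in expanders, but at the cost of powers of
$\log n$; see~\cite{HMMP,LPP,Muy}. In this paper we give a method which has
neither limitation.

Let $J$ be the all-ones matrix and let $\|\cdot\|$ be the operator norm. We
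call an $n$-vertex digraph $G$ \emph{$\eps$-mixing} if there is a doubly
stochastic matrix $A$, with $A_{xy}=0$ whenever $xy\notin E(G)$, such that
$\|A-J/n\|\leq\eps$. A $d$-regular digraph with second singular value $\lambda$
is $\frac\lambda d$-mixing. So is an $(n,d,\lambda)$-graph, when each edge is
replaced by two opposite edges.

\begin{theorem}\label{thm:cycles}
There exists an absolute constant $\eps>0$ such that every $\eps$-mixing
digraph contains every orientation of a Hamilton cycle.
\end{theorem}

The \emph{cycle rank} of a multigraph $F$ with $k$ components is
$\beta(F)=e(F)-|V(F)|+k$. Ignoring directions, set
\[
 \mu(H)=\max\Bigl\{\frac{\beta(F)}{e(F)}:F\subseteq H,\ e(F)\geq1\Bigr\},
\]
with $\mu(H)=0$ if $H$ has no edges. Thus $\mu(H)=1-1/m_1(H)$, where
$m_1(H)=\max e(F)/(|V(F)|-1)$ is the usual $1$-density. Our main result is the
following.

\begin{theorem}\label{thm:main}
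For all $\Delta\in\mathbb N$ there exists $C>0$ such that the following holds.
If $H$ is an $n$-vertex oriented graph with maximum total degree at most
$\Delta$, then every $(2n^{\mu(H)})^{-C}$-mixing digraph on $n$ vertices
contains a copy of $H$.
\end{theorem}

A Hamilton cycle has $\mu=\frac1n$, so Theorem~\ref{thm:main} implies
Theorem~\ref{thm:cycles}. For comparison, a binomial random graph of average
degree $C n^{\mu(H)}\log n$ contains a given bounded degree graph $H$ with high
probability~\cite{KMP}. Theorem~\ref{thm:main} is a deterministic counterpart
in which the exponent is multiplied by a constant and the logarithm is absent.
The exponent has the correct order whenever $\mu(H)$ is attained on a subgraph
which is not too large.

\begin{proposition}\label{prop:sharp}
Let $F$ be a graph with at most $\sqrt n$ edges, and set
$\alpha=\beta(F)/e(F)$. If $n^\alpha$ exceeds a suitable absolute constant,
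then some $n^{-\alpha/700}$-mixing digraph on $n$ vertices contains no
orientation of $F$.
\end{proposition}

\subsection{Applications}

We have $\mu\leq\frac1\ell$ for a union of disjoint cycles of length at least
$\ell$, and for a subdivision in which each edge becomes a path of length at
least $\ell$. By Euler's formula, $\mu\leq\frac2\ell$ for a planar graph of
girth at least $\ell$. This gives the following.

\begin{corollary}\label{cor:lengths}
For all $\Delta$ there exists $C$ such that, for all $\ell$, every
$(2n^{1/\ell})^{-C}$-mixing digraph on $n$ vertices contains every orientation
of every $n$-vertex graph of maximum degree at most $\Delta$ which is
\begin{enumerate}
\item a $2$-factor whose cycles have length at least $\ell$,
\item a subdivision whose subdivided edges have length at least $\ell$, or
\item a planar graph of girth at least $\ell$.
\end{enumerate}
\end{corollary}

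For $\ell\geq c\log n$ the hypothesis asks only for a constant spectral ratio.
By Proposition~\ref{prop:sharp}, no constant ratio suffices for cycles of
length $o(\log n)$. For undirected $(n,d,\lambda)$-graphs, Hyde, Morrison,
M\"uyesser, and Pavez-Sign\'e~\cite{HMMP} found cycle factors with
polylogarithmic cycle lengths, and Lee, Pavez-Sign\'e, and Petrov~\cite{LPP}
found nearly balanced spanning clique subdivisions. Both results assume that
$d/\lambda$ is at least a power of $\log n$. Morris~\cite{Morris} found every
$2$-factor when $\lambda\leq cd^2/n$, which forces $d$ to be polynomial in $n$.

Forests are the case $\mu=0$.

\begin{corollary}\label{cor:trees}
For all $\Delta$ there exists $\eps>0$ such that every $\eps$-mixing digraph
contains every oriented spanning tree of maximum total degree at most $\Delta$.
\end{corollary}

The undirected case of Corollary~\ref{cor:trees} is the statement asked for by
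Alon, Krivelevich, and Sudakov~\cite{AKS}. It was proved in~\cite{HMMP} under
the assumption $d/\lambda\geq C\log^3n$.

\subsection{Overview}

Section~\ref{sec:motivation} describes the strategy. In Section~\ref{sec:thin}
we find a spanning regular expander inside $G$ whose small subgraphs are about
as sparse as those of a random digraph. Section~\ref{sec:analytic} gives a
criterion for a sum of Taylor coefficients to be nonzero. In
Section~\ref{sec:loops} we bring the number of embeddings of $H$ into the form
required by this criterion, and Section~\ref{sec:branching} bounds the error
term. Section~\ref{sec:concluding} lists some open problems.

\subsection{Notation}

Digraphs have no loops, but may contain both $xy$ and $yx$. Oriented graphs
contain at most one of these. A digraph is \emph{$D$-regular} if all indegrees
and outdegrees equal $D$. We write $e(S,T)$ for the number of edges from $S$ to
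$T$. A set of edges is also regarded as an undirected multigraph on the
vertices it touches, and two parallel edges count as a cycle. Logarithms are
natural unless a base is shown.

If $A$ shows that $G$ is $\eps$-mixing, then $A$ has zero diagonal, and hence
\begin{equation}\label{eq:entries}
 \tfrac1n\leq\eps\quad\text{and}\quad A_{xy}\leq2\eps\ \text{ for all }x,y.
\end{equation}

\section{Motivation}\label{sec:motivation}

Nothing in this section is used in the proofs. The pipelines of~\cite{HT,DeB}
are sequences of random sets with perfect matchings between consecutive sets.
In a digraph of constant degree, a random set of $o(n)$ vertices spans almost
no edges, so it has no expansion to inherit. We therefore do not construct an
embedding. We count embeddings instead.

Write $A=J/n+B$ and expand the weighted number of embeddings in powers of $B$.
A related expansion was used for Latin squares by Eberhard, Manners, and
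Mrazovi\'c~\cite{EMM}. The terms are far too large to bound one at a time.
The loop series of Chertkov and Chernyak~\cite{CC} regroups them into an
explicit main factor times a sum over multigraphs $F$ of minimum degree at
least two. The components of $F$ which are cycles can be summed, and they join
the main factor. Each remaining $F$ is of one of two kinds. If it has many
branch vertices, then such subgraphs are rare in a locally sparse host. If it
has few, then it consists mostly of long paths, and the sum over their
positions is small because $\|B\|$ is small. Finally, the requirement that
different terms use different vertices is expressed by auxiliary complex
variables, and a zero-freeness argument shows that it causes no fatal
cancellation.

\section{Thin subdigraphs of expanders}\label{sec:thin}

Let $G$ be a digraph on an $n$-set $V$. Its \emph{links} are of two kinds. There
is an \emph{edge link} from $x$ to $y$ for each $xy\in E(G)$, and a \emph{mean
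link} from $x$ to $y$ for each ordered pair of distinct vertices. If $G$ is
$D$-regular, set $b_f=\frac1D$ for edge links and $b_f=-\frac1n$ for mean links.

A set $F$ of links is \emph{branching} if it has minimum degree at least two
and no component is a cycle. We allow $F=\varnothing$. The \emph{excess} of $F$
is $q(F)=|F|-|V(F)|$, and its \emph{branch vertices} are those of degree at
least three. A \emph{line} is a path or cycle which starts and ends at branch
vertices and whose inner vertices have degree two. A branching set with $b$
branch vertices and $r$ lines has $r-b=q(F)$ and $2r\geq3b$. Hence
\begin{equation}\label{eq:lines}
 b\leq2q(F)\quad\text{and}\quad r\leq3q(F).
\end{equation}

\begin{definition}[Thin digraph]
A regular digraph is \emph{$K$-thin} if, for all $1\leq s<n$ and $q\geq1$, the
sum of $\prod_{f\in F}|b_f|$ over all branching sets $F$ with $s$ links and
excess $q$ is at most $K^s(s/n)^{q/2}$.
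\end{definition}

Given $m$, set $L(s)=\frac{\log(n/s)}{3\log m}$. A set $F$ of $s$ edges is
\emph{$m$-dense} if $\beta(F)\geq1$ and $s\leq\beta(F)L(s)$.

\begin{proposition}\label{prop:thin}
There exist absolute constants $K$ and $m_0$ such that the following holds for
all integers $m\geq m_0$. Every $\frac12m^{-64}$-mixing digraph has a spanning
regular subdigraph which is $K$-thin, has no $m$-dense set of edges, and whose
normalized adjacency matrix $A$ satisfies $\|A-J/n\|\leq20m^{-1/6}$.
\end{proposition}

The use of the local lemma to remove short cycles from an expander is due to
Kun~\cite{Kun}; see also Benjamini, Fr\k{a}czyk, and Kun~\cite{BFK}. We need
the following known results.

\begin{enumerate}[label=(\Alph*)]
\item\label{KLS} (Kyng, Luh, and Song~\cite{KLS}, strengthening~\cite{MSS}.)
Let $\xi_i$ be independent real random variables with finite support, let $u_i$
be vectors, and set $\sigma^2=\|\sum_i\operatorname{Var}(\xi_i)(u_iu_i^*)^2\|$.
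Some outcome satisfies $\|\sum_i(\xi_i-\E\xi_i)u_iu_i^*\|\leq4\sigma$.
\item\label{BL} (Bilu and Linial~\cite[Lemma~3.3]{BL}, applied to the symmetric
dilation.) Let $N$ be a real matrix whose rows and columns have $\ell_1$-norm at
most $3$. If $\delta\leq\frac12$ and
$|\mathbf 1_S^{\mathsf T}N\mathbf 1_T|\leq\delta\sqrt{|S||T|}$ for all $S,T$, then
$\|N\|=O(\delta\log\frac1\delta)$.
\item\label{LLL} (The local lemma, in the form of~\cite{HSS}.) For events
determined by independent variables, write $E\sim E'$ if they depend on a common
variable. Suppose that each bad event $E$ has a number $x_E<1$ with
$\Pr(E)\leq x_E\prod_{E'\sim E}(1-x_{E'})$, the product being over other bad
events. With positive probability no bad event occurs. Conditional on this, any
event $E_0$ has probability at most $\Pr(E_0)\prod_{E\sim E_0}(1-x_E)^{-1}$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
Let $\frac1d\leq\delta\leq\frac1{20}$. Suppose that a digraph with adjacency
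matrix $X$ has all indegrees and outdegrees in $[(1-\delta)d,(1+\delta)d]$, and
that $\|X/d-J/n\|\leq\delta$. It has a spanning $D$-regular subdigraph with
$D=\lfloor(1-5\delta)d\rfloor$, whose adjacency matrix $X'$ satisfies
$\|X'/D-J/n\|\leq20\delta$.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, the subdigraph exists if
$e(S,T)\geq D(|S|+|T|-n)$ for all $S,T$. Write $|S|=a$ and $|T|=n-r$. By
symmetry we may assume $r<a\leq n-r$, so $r<\frac n2$. If $a\geq\frac32r$, then
$e(S,T)\geq(1-\delta)da-(1+\delta)dr\geq(1-5\delta)d(a-r)$. Otherwise,
$e(S,V\setminus T)\leq d(\frac{ar}n+\delta\sqrt{ar})\leq(\frac12+\delta)da$, and so
$e(S,T)\geq\frac13da\geq d(a-r)$.

At most $7\delta d$ edges are deleted in each direction at each vertex, and
$d-D\leq6\delta d$. Thus $\|X'-DJ/n\|\leq14\delta d\leq20\delta D$.
\end{proof}

In a multigraph with positive edge weights, the weight of a set of edges or of
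a walk is the product of the weights of its edges.

\begin{lemma}\label{lem:count}
Consider a multigraph with weighted degrees at most $K_0$. Let $0<\kappa\leq1$
and $s\geq1$. Suppose that some walks are called good, and that, for all
$\ell\geq1$ and all sets $U$ of at most $s$ vertices, the good walks of length
$\ell$ with both ends in $U$ have total weight at most $K_0^\ell s\kappa$. Fix
vertices $x_1,\ldots,x_k$. Consider the subgraphs with $s$ edges and at most $s$
vertices which are edge-disjoint unions of
\begin{enumerate}
\item a forest with $k$ components, each containing one $x_i$, and
\item paths and cycles which start and end in the forest, at least $g$ of them good.
\end{enumerate}
Their total weight is at most $(\e^4K_0)^s\kappa^g$.
\end{lemma}

\begin{proof}
Multiply all edge weights by $1/(\e K_0)$. Let $f_h$ be the maximum, over $x$, of
the total weight of the trees of depth at most $h$ rooted at $x$. We have $f_0=1$
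and $f_{h+1}\leq\exp(f_h/\e)$, so $f_h\leq\e$. Hence the forests have total weight
at most $\e^k\leq\e^s$. Fix a forest with at most $s$ vertices, and multiply the
weight of each good walk by a further $1/\kappa$. The nontrivial walks with both
ends in the forest now have total weight at most
$2s\sum_{\ell\geq1}\e^{-\ell}\leq2s$. So all sets of such walks have total weight
at most $\e^{2s}$. Undoing the two rescalings gives the bound.
\end{proof}

We apply the lemma as follows. Let $F_0$ be a union of lines of $F$. Take a
maximal forest made of lines in $F_0$, and extend it to a maximal forest made of
lines in $F$. Exactly $\beta(F)$ lines lie outside this forest, and exactly
$\beta(F_0)$ of them lie in $F_0$.

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
\emph{Step 1: bounded degree.} Let $A_0$ show that the given digraph is mixing,
and set $d=m^{64}$. By~\eqref{eq:entries}, there are independent Bernoulli
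variables $\xi_{xy}$ with means $d(A_0)_{xy}$. Apply~\ref{KLS} with
$u_{xy}=(e_x,e_y)\in\mathbb R^{2n}$. Here $(uu^*)^2=2uu^*$, so $\sigma^2\leq4d$.
The diagonal entries and the off-diagonal block of the conclusion give a
subdigraph with all degrees $d\pm8\sqrt d$ and with $\|X-dA_0\|\leq8\sqrt d$.
Lemma~\ref{lem:regular} now gives a spanning $d_1$-regular subdigraph $G_1$, where
$\frac d2\leq d_1\leq d$, whose normalized adjacency matrix satisfies
$\|A_1-J/n\|\leq m^{-30}$. Ignoring directions, the number of walks of length
$\ell$ in $G_1$ with both ends in a set $U$ is therefore at most
\begin{equation}\label{eq:walks}
 (2d_1)^\ell|U|\bigl(m^{-30\ell}+|U|/n\bigr).
\end{equation}

\emph{Step 2: removing dense sets.} Call an $m$-dense set $F$ \emph{balanced} if
it is connected, has minimum degree at least two, and
$\beta(F')\leq|F'|\beta(F)/|F|$ for all $F'\subseteq F$. Every $m$-dense set
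contains a balanced one: take a smallest subset maximizing $\beta(F')/|F'|$, and
note that $L$ is decreasing.

Form $G_2$ by keeping each edge of $G_1$ independently with probability
$p=m/d_1$, and set $\delta=m^{-1/5}$. We define three kinds of bad event $E$, each
with a vertex set $V(E)$.
\begin{enumerate}[label=(\alph*)]
\item $V(E)=\{x\}$, and the indegree or outdegree of $x$ differs from $m$ by more
than $\delta m$.
\item $V(E)=S\cup T$ is connected in $G_1$, and
$|e_{G_2}(S,T)-pe_{G_1}(S,T)|>\delta^2m|S\cup T|$.
\item $V(E)=V(F)$ for a balanced $m$-dense set $F$, and $F\subseteq G_2$.
\end{enumerate}
Set $x_E=\e^{|V(E)|}\Pr(E)$. We claim that $\sum_{E:x\in V(E)}x_E\leq\frac14$ for
all $x$.

An event of kind~(a) has $x_E\leq4\e\exp(-m^{3/5}/3)\leq\frac1{100d}$. There are at
most $(6\e d)^k$ events of kind~(b) on $k$ vertices including $x$, and each has
probability at most $2\exp(-m^{1/5}k/3)$. Their contribution tends to zero as
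$m\to\infty$.

For kind~(c), fix $s=|F|$ and $\beta=\beta(F)$, and treat $x$ as an additional
branch vertex. There are at most $3\beta$ lines. Call a walk good if its length
is at least $\frac s{10\beta}$. The lines which are not good have at most $0.3s$
edges in total, so their union has cycle rank at most $0.3\beta$. Since $F$ is
$m$-dense, $s/n\leq m^{-3s/\beta}$. By~\eqref{eq:walks}, Lemma~\ref{lem:count}
applies with edge weights $1/d_1$, $K_0=2$, $k=1$, $\kappa=2m^{-3s/\beta}$, and
$g=0.7\beta$. These events thus contribute at most
$(\e m)^s(2\e^4)^s\kappa^{g}\leq(4\e^5m^{-1.1})^s$. Summing over $\beta\leq s$ and
over $s$ proves the claim.

If $E\sim E'$, then either $V(E)\cap V(E')\neq\varnothing$, or both events are of
kind~(a) and their vertices are adjacent in $G_1$. Hence
$\sum_{E'\sim E}x_{E'}\leq\frac12|V(E)|$, and~\ref{LLL} applies. From now on we
condition on no bad event occurring. For all $F\subseteq E(G_1)$, we then have
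\begin{equation}\label{eq:spread}
 \Pr(F\subseteq G_2)\leq p^{|F|}\e^{|V(F)|}\leq(\e^2p)^{|F|}.
\end{equation}

Let $X_2$ be the adjacency matrix of $G_2$, and set $N=X_2/m-A_1$. We have
$|\mathbf 1_S^{\mathsf T}N\mathbf 1_T|\leq2\delta\sqrt{|S||T|}$ for all $S,T$. If
$|S|$ and $|T|$ are within a factor $\delta^{-2}$, this follows from~(b) by
splitting $S\cup T$ into components. Otherwise it follows from~(a). By~\ref{BL},
$\|X_2/m-J/n\|\leq m^{-1/6}$. Lemma~\ref{lem:regular} gives a $D$-regular
subdigraph of $G_2$ with $D\geq\frac m2$ and the required norm bound. It has no
$m$-dense set.

\emph{Step 3: thinness.} Give the edge links of $G_2$ weight $\frac2m$ and the mean
links weight $\frac1n$. Let $W_{s,q}$ be the total weight of the branching sets with
$s<n$ links and excess $q$. By~\eqref{eq:spread}, $\E W_{s,q}$ is at most the
corresponding sum for $G_1$, with edge links of weight $15/d_1$, taken over sets
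which contain no $m$-dense set of edges.

Call a walk good if it uses a mean link or has length at least $L(s)/10$.
By~\eqref{eq:walks}, the good walks of length $\ell$ with both ends in a set of
order at most $s$ have total weight at most
$(2\cdot30^\ell+2\ell\,32^{\ell-1})s^2/n\leq100^\ell s^2/n$. By~\eqref{eq:lines},
the union $F_0$ of the lines which are not good has at most $0.3qL(s)$ edges. It
is not $m$-dense, so $\beta(F_0)\leq0.3q$. A set with $k$ components has cycle
rank $q+k$. Lemma~\ref{lem:count}, with $\kappa=s/n$ and $g=k+0.7q$, gives
\[
 \E W_{s,q}\leq\sum_{k\geq1}\frac{n^k}{k!}(100\e^4)^s\Bigl(\frac sn\Bigr)^{k+0.7q}
 \leq(100\e^5)^s\Bigl(\frac sn\Bigr)^{q/2}.
\]
Set $K=400\e^5$. Since $q\leq s$ and $\sum_ss4^{-s}<1$, Markov's inequality gives
an outcome with $W_{s,q}\leq K^s(s/n)^{q/2}$ for all $s,q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
The complete digraph is $\frac1{n-1}$-mixing. Apply Proposition~\ref{prop:thin} to
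it with $m=\lfloor n^{\alpha/100}\rfloor$. We have $20m^{-1/6}\leq n^{-\alpha/700}$.
Also $L(e(F))\geq1/\alpha$, so every copy of $F$ would be $m$-dense.
\end{proof}

\section{Lemmas on multilinear coefficients}\label{sec:analytic}

Let $\Omega=\{z\in\mathbb C^N:|z_i|<4\text{ for all }i\}$ and
$\Omega_3=\{z:|z_i|\leq3\text{ for all }i\}$. For a holomorphic function $g$ on
$\Omega$, let $\varphi(g)$ be the sum of the Taylor coefficients of all multilinear
monomials, including the constant term. Thus $\varphi$ vanishes on multiples of
$z_i^2$.

For $a\geq1$, let $\nu_a$ be the signed measure on the circle
$\{\frac2a\e^{i\vartheta}\}$ with density $(1+a\cos\vartheta)\frac{d\vartheta}{2\pi}$.
Its total variation is at most $a$, and
\begin{equation}\label{eq:nu}
 \int1\,d\nu_a=\int\xi\,d\nu_a=1,\qquad\int\xi^k\,d\nu_a=0\quad(k\geq2).
\end{equation}
In particular, $\nu_1$ is a probability measure, and
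$\varphi(g)=\E g(\eta_1,\ldots,\eta_N)$ for independent $\eta_i$ with law $\nu_1$.

\begin{lemma}\label{lem:moments}
For all $r$ there exists $R$ with the following property. Given complex numbers
$c_\alpha$, $\alpha\in\mathbb Z_{\geq0}^r$, with $c_0=1$ and $|c_\alpha|\leq3$,
there is a random vector $y\in\mathbb C^r$ with $|y_i|=R$ and
$\E y^\alpha=c_\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
Let $y_j=R\e^{i\vartheta_j}$, where $\vartheta$ has density
$1+2\operatorname{Re}\sum_{\alpha\neq0}c_\alpha R^{-|\alpha|}\e^{-i\alpha\cdot\vartheta}$
relative to the uniform measure. This is nonnegative when $R$ is large.
\end{proof}

The next lemma is in the spirit of the zero-freeness results in~\cite{Bar}. The
proof runs a Glauber dynamics on complex states; a different complex extension
of Glauber dynamics was introduced by Liu, Wang, Yin, and Yu~\cite{LWYY}.

\begin{lemma}\label{lem:zerofree}
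Let $\Phi$ and $g$ be holomorphic on $\Omega$. Suppose that $|\Phi|\leq M$ and
$|\partial_i\Phi|\leq\frac1{10}$ on $\Omega$ for all $i$, and that
$|g-1|\leq\frac12$ on $\Omega_3$. We have
\[
 \tfrac12\e^{-M}\leq|\varphi(g\e^\Phi)|\leq\tfrac32\e^M.
\]
\end{lemma}

\begin{proof}
Set $m_i=(1+\partial_i\Phi)^{-1}|_{z_i=0}$, so that $|m_i-1|\leq\frac19$ on $\Omega$.
Cauchy's estimate gives $|m_i(z)-m_i(z')|\leq\frac19\|z-z'\|_\infty$ for
$z,z'\in\Omega_3$. To \emph{update} coordinate $i$, replace $z_i$ by $m_i(z)\eta$,
where $\eta$ is a fresh variable with law $\nu_1$. This maps $\Omega_3$ into itself.
The expected value of a holomorphic function $h$ after the update is
$P_ih=(h+m_i\partial_ih)|_{z_i=0}$, which does not depend on $z_i$. Applying
$\varphi$ in the variable $z_i$ alone to either $h\e^\Phi$ or $(P_ih)\e^\Phi$ gives
$\e^\Phi(h+h\partial_i\Phi+\partial_ih)|_{z_i=0}$. Therefore
$\varphi(h\e^\Phi)=\varphi((P_ih)\e^\Phi)$.

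A \emph{sweep} updates each coordinate once, in order. If two points of $\Omega_3$
are swept using the same variables $\eta$, their $\ell_\infty$-distance is
multiplied by at most $\frac29$. So the expected value of $h$ after $k$ sweeps
depends less and less on the starting point, uniformly on $\Omega_3$, as
$k\to\infty$. Let $\nu$ be a weak limit point of the law after $k$ sweeps from $0$.
Since $\varphi$ is an expectation over points of $\Omega_3$, we obtain
\[
 \varphi(h\e^\Phi)=\varphi(\e^\Phi)\int h\,d\nu
\]
for all holomorphic $h$. Taking $h=\e^{-\Phi}$ gives $|\varphi(\e^\Phi)|\geq\e^{-M}$,
and clearly $|\varphi(\e^\Phi)|\leq\e^M$. Now take $h=g$.
\end{proof}

\section{A loop expansion for embeddings}\label{sec:loops}

Let $H$ be as in Theorem~\ref{thm:main}, and set $\mu=\mu(H)$ and $\Gamma=2n^\mu$.
From now on, all constants, including implicit ones, depend only on $\Delta$.
Since $\Gamma\geq2$, every constant is at most $\Gamma^{O(1)}$. Set
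$\eps=\Gamma^{-C_0}$, where $C_0$ is a large constant chosen after all the others.

Apply Proposition~\ref{prop:thin} with $m=\lceil(20/\eps)^6\rceil=\Gamma^{O(C_0)}$.
It shows that, to prove Theorem~\ref{thm:main}, we may assume the following. The
digraph $G$ is $D$-regular and $K$-thin, and its normalized adjacency matrix is
$A=J/n+B$, where $\|B\|\leq\eps$. By~\eqref{eq:entries}, $\frac1n\leq\eps$ and
$\frac1D\leq2\eps$. We call the elements of $V=V(G)$ \emph{sites}.

\subsection{From a zero-free disc to an embedding}

For $S\subseteq E(H)$, let $v(S)$ be the number of vertices touched by $S$, and set
\[
 \inj(S)=\sum_{\pi}\prod_{uv\in S}nB_{\pi(u)\pi(v)},\qquad
 Y(\zeta)=\sum_{S\subseteq E(H)}\Bigl(\frac\zeta n\Bigr)^{v(S)}\inj(S).
\]
Here $\pi$ ranges over the injections from the vertices touched by $S$ to $V$.

\begin{proposition}\label{prop:disc}
For all complex $\zeta$ with $|\zeta|\leq4$, we have
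$\frac12\e^{-n/100}\leq|Y(\zeta)|\leq\frac32\e^{n/100}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z=\sum_\pi\prod_{uv\in E(H)}nA_{\pi(u)\pi(v)}$, the sum being over all
bijections $\pi\colon V(H)\to V$. It suffices to prove $Z>0$. Since $nA=J+nB$,
\[
 Z=\sum_S(n-v(S))!\,\inj(S)=n^{n+1}\int_0^\infty r^nY(1/r)\e^{-nr}\,dr.
\]
On $[0,4]$ the polynomial $Y$ is real and has no zero, and $Y(0)=1$. Hence
$Y(1/r)\geq\frac12\e^{-n/100}$ for $r\geq\frac14$. The function $r^nY(1/r)$ is also
a polynomial. By the maximum principle, its modulus is at most
$\frac324^{-n}\e^{n/100}$ for $|r|\leq\frac14$. Since
$\int_0^\infty r^n\e^{-nr}\,dr=n!/n^{n+1}\geq\e^{-n}/n$, we get
\[
 n^{-n-1}Z\geq\tfrac12\e^{-n/100}\bigl(\e^{-n}/n-4^{-n}\bigr)-4^{-n}\e^{n/100}>0,
\]
because $n\geq1/\eps$ is large.
\end{proof}

It remains to prove Proposition~\ref{prop:disc}. Fix $\zeta$ with $|\zeta|\leq4$.

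\subsection{An algebra for the half-edges of $H$}

Each edge $e=uv$ of $H$ has a \emph{half-edge} $e^+$ at $u$ and a half-edge $e^-$ at
$v$. Let $\cA$ be the commutative complex algebra generated by symbols $\psi_h$, one
for each half-edge. The relations are $\psi_h^2=0$, and $\psi_h\psi_{h'}=0$ if $h$
and $h'$ are at different vertices. An element of $\cA$ has the form
$p=\sum_Ip_I\psi_I$, where $\psi_I=\prod_{h\in I}\psi_h$ and each $I$ is a set of
half-edges at a single vertex. The ideal $\cN=\{p:p_\varnothing=0\}$ satisfies
$\cN^{\Delta+1}=0$.

Introduce a complex variable $\theta_u$ for each $u\in V(H)$, and define
\[
 T(p)=p_\varnothing+\frac\zeta n\sum_u\theta_u\sum_{\varnothing\neq I\text{ at }u}p_I,
 \qquad
 \Lambda=n\sum_{e\in E(H)}\psi_{e^+}\otimes\psi_{e^-}\in\cA\otimes\cA.
\]
We place a copy of $\cA$ at each site. For a tensor $Q\in\cA\otimes\cA$ and a link
$f$, let $Q_f\in\cA^{\otimes V}$ have the first factor of $Q$ at the tail of $f$
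and the second at its head. We claim that
\begin{equation}\label{eq:network}
 Y(\zeta)=\varphi\Bigl(T^{\otimes V}\prod_f(1+b_f\Lambda_f)\Bigr),
\end{equation}
where $\varphi$ acts on the variables $\theta_u$. Indeed, a term of the product labels
some links with edges of $H$. It is nonzero only if the half-edges at each touched
site are distinct and lie at one vertex $u$, and that site then contributes
$\zeta\theta_u/n$. The term is multilinear precisely when these vertices are
distinct. Such a term consists of a set $S\subseteq E(H)$, an injection $\pi$, and a
link from $\pi(u)$ to $\pi(v)$ for each $uv\in S$. Finally, for $x\neq y$ the numbers
$b_f$ of the links from $x$ to $y$ sum to $B_{xy}$.

We need a norm which also controls the dependence on $\theta$. Set
\[
 |p|_u=|p_\varnothing|+\sum_{\varnothing\neq I\text{ at }u}|p_I|,\qquad
 |p|_\infty=\max_u|p|_u,\qquad|p|_1=\frac1n\sum_u|p|_u.
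\]
Let $\cB$ be the space of holomorphic maps $p$ from the polydisc
$\{|\theta_u|<4\}$ to $\cA$ for which
\[
 \nn p=\sup_\theta|p|_\infty+n\max_v\sup_\theta|\partial_{\theta_v}p|_1
\]
is finite. Each $|\cdot|_u$ is submultiplicative, so $\cB$ is a Banach algebra. We
call its $\mathbb C$-valued elements \emph{scalars}, and write $\cB_0$ for the closed
ideal of $\cN$-valued elements. All algebraic operations are performed pointwise in
$\theta$. Define
\[
 \cS^+p=(\id\otimes T)\bigl(\Lambda(1\otimes p)\bigr),\qquad
 \cS^-p=(T\otimes\id)\bigl(\Lambda(p\otimes1)\bigr).
\]
For $e=uv$, the coefficient of $\psi_{e^+}$ in $\cS^+p$ is $\zeta\theta_v\sum_Ip_I$,
summed over the sets $I$ at $v$, including $\varnothing$, with $e^-\notin I$. This
formula, its counterpart for $\cS^-$, and the definition of $T$ show that $T$,
$\cS^+$, and $\cS^-$ are linear maps on $\cB$ of norm $O(1)$. The maps $\cS^\pm$
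take values in $\cB_0$.

\subsection{Removing vertices of degree one}

Edge links have \emph{type} $1$ and mean links have type $2$. Write $b_1=\frac1D$,
$b_2=-\frac1n$, $D_1=D$, and $D_2=n-1$. Each site is the tail of $D_\tau$ links of
type $\tau$, and the head of $D_\tau$ such links. The following lemma is the change
of basis behind the loop series~\cite{CC}. Because $G$ is regular, we can make the
same change at every site.

\begin{lemma}\label{lem:gauge}
There exist $W\in\cB$, a scalar $\Phi_0$, and tensors $R_1,R_2$ with the following
properties. Set $\omega(p)=T(pW)/T(W)$, and write $R_f=(R_\tau)_f$ for a link $f$ of
type $\tau$.
\begin{enumerate}
\item $T^{\otimes V}\prod_f(1+b_f\Lambda_f)=\e^{\Phi_0}\,\omega^{\otimes V}\prod_f(1+R_f)$.
\item $\nn{W-1}=O(\eps)$ and $\nn{\Phi_0/n}=O(\eps)$.
\item $(\omega\otimes\id)R_\tau=(\id\otimes\omega)R_\tau=0$ for $\tau\in\{1,2\}$.
\item $R_1=b_1(R'+\eps R'')$ and $R_2=b_2R'$, where $R'$ and $R''$ are sums of $O(1)$
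tensors of the form $p\otimes p'$ or $\Lambda(p\otimes p')$, with
$\nn p,\nn{p'}=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $T(1)=1$, there is a constant $r>0$ such that the maps
$\Theta^\pm(p)=\cS^\pm p/T(p)$ are holomorphic on the ball $\nn{p-1}<4r$. We may
assume that $r\leq\frac12$, and that these maps are bounded by a constant $C_1$ and
have Lipschitz constant $O(1)$ on this ball. Consider the tuples
$(w,a_1^+,a_1^-,a_2^+,a_2^-)\in\cB_0^5$ with $\nn w<r$ and $\nn{a_\tau^\pm}<2C_1$.
Set $M_\tau^\pm=1+b_\tau a_\tau^\pm$, and define a new tuple by
\[
 \tilde a_\tau^\pm=\Theta^\pm\bigl(\e^w/M_\tau^\mp\bigr),\qquad
 \tilde w=\sum_{\tau,\pm}D_\tau\log\bigl(1+b_\tau\tilde a_\tau^\pm\bigr).
\]
As $M_\tau^\pm=1+O(\eps)$, we have $\nn{\tilde a^\pm_\tau}\leq C_1$ and
$\tilde a_1^\pm-\tilde a_2^\pm=O(\eps)$. Since $D_1b_1=1$ and $D_2b_2=-1+\frac1n$, it
follows that $\tilde w=O(\eps)$. The Earle--Hamilton theorem~\cite{EH} says that a
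holomorphic map from a bounded domain in a Banach space to a subset at positive
distance from its complement has a fixed point. Take a fixed point of our map, and set
\[
 W=\e^w=\prod_{\tau,\pm}(M_\tau^\pm)^{D_\tau},\qquad
 T_\tau^\pm(p)=\frac{T(pW/M_\tau^\pm)}{T(W/M_\tau^\pm)}.
\]
The fixed point equations say that
\begin{equation}\label{eq:bp}
 M_\tau^+=(\id\otimes T_\tau^-)(1+b_\tau\Lambda),\qquad
 M_\tau^-=(T_\tau^+\otimes\id)(1+b_\tau\Lambda).
\end{equation}
Let $N_\tau=(T_\tau^+\otimes T_\tau^-)(1+b_\tau\Lambda)$. By~\eqref{eq:bp},
$N_\tau=T_\tau^\pm(M_\tau^\pm)=T(W)/T(W/M_\tau^\pm)$ for both signs. Therefore
$\omega(p/M_\tau^\pm)=T_\tau^\pm(p)/N_\tau$. Define $R_\tau$ by
\[
 1+b_\tau\Lambda=N_\tau^{-1}(M_\tau^+\otimes M_\tau^-)(1+R_\tau).
\]
The factors $M_\tau^\pm$ at each site multiply to $W$. This gives~(i) with
$\Phi_0=n\log T(W)-n\sum_\tau D_\tau\log N_\tau$. By~\eqref{eq:bp},
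\[
 (\id\otimes\omega)(1+R_\tau)=(M_\tau^+)^{-1}(\id\otimes T_\tau^-)(1+b_\tau\Lambda)=1,
\]
and the other half of~(iii) is symmetric.

We have $N_\tau=1+b_\tau h_\tau$, where $h_\tau=T_\tau^+(a_\tau^+)$ satisfies
$h_\tau=O(1)$ and $h_1-h_2=O(\eps)$ in $\cB$. This proves~(ii). Finally, set
$p^+=(h_\tau-a_\tau^+)/M_\tau^+$, $p^-=-a_\tau^-/M_\tau^-$, and
$P^\pm=1+b_\tau p^\pm$. We have $1+R_\tau=(1+b_\tau\Lambda)(P^+\otimes P^-)$, so
\[
 R_\tau/b_\tau=\Lambda(P^+\otimes P^-)+p^+\otimes P^-+1\otimes p^-.
\]
Each of $p^\pm$ and $P^\pm$ has norm $O(1)$ and changes by $O(\eps)$ when $\tau$
changes. This proves~(iv).
\end{proof}

In each tensor $p\otimes p'$ from~(iv), split both factors into a scalar and an
element of $\cB_0$. This gives
\[
 R_f=\sum_j\gamma_j(f)\,(Q_j)_f,
\]
where $j$ ranges over a set of $O(1)$ \emph{species}. For each $j$, either
$\gamma_j(f)=b_f$ for all $f$, or $\gamma_j(f)$ is $\eps b_f$ on edge links and zero
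on mean links. A species is \emph{rigid} if $Q_j=\Lambda(p\otimes p')$. Otherwise it
is \emph{loose}, and $Q_j=c_j\,p_i\otimes p_{i'}$. Here $c_j$ is a scalar, $p_0=1$, and
$p_1,\ldots,p_r\in\cB_0$ is a fixed list with $r=O(1)$. All these elements have norm
$O(1)$. Let $B_j$ be the matrix whose $xy$ entry is the sum of $\gamma_j(f)$ over the
links $f$ from $x$ to $y$. It equals $B+I/n$ or $\eps A$, so $\|B_j\|\leq2\eps$.

Suppose that each edge of a multigraph is given a direction and a species. Its
\emph{value} is obtained by multiplying the corresponding tensors $Q_j$ and applying
$\omega$ at each vertex.

\begin{lemma}\label{lem:values}
A path with $\ell\geq1$ edges has a value of norm $\e^{O(\ell)}$ in $\cB$. This
remains true if elements of norm $O(1)$ are multiplied in at its ends. A cycle with
$\ell$ edges has a value of norm $\Gamma^{O(\ell)}$.
\end{lemma}

\begin{proof}
The map $p\mapsto(\omega\otimes\id)((p\otimes1)Q_j)$ has norm $O(1)$ on $\cB$. It
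equals $c_j\omega(pp_i)p_{i'}$ if $j$ is loose, and $p''\cS^-(pp'W)/T(W)$ if
$Q_j=\Lambda(p'\otimes p'')$. The same holds with the two factors interchanged.
Composing these maps along a path proves the first two assertions.

A cycle with a loose edge can be opened at that edge. Suppose that all its edges are
rigid. Its value vanishes unless $H$ has a closed non-backtracking walk of length
$\ell$. In that case $\mu\ell\geq1$, so $n\leq\Gamma^\ell$. Expanding one factor
$\Lambda$ into its $O(n)$ terms then opens the cycle and gives the bound
$n^2\e^{O(\ell)}$.
\end{proof}

\subsection{Summing the cycles}

For a set $F$ of links, write $\omega(F)=\omega^{\otimes V}\prod_{f\in F}R_f$. This is
multiplicative over the components of $F$. By Lemma~\ref{lem:gauge}(iii), it vanishes
if $F$ has a vertex of degree one. Introduce a variable $z_x$ for each site, and set
$z^F=\prod_{x\in V(F)}z_x$ and $Z=\operatorname{diag}(z_x)$. Define
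\[
 \Phi_1=\sum_{F\text{ a }2\text{-cycle}}\omega(F)z^F
 +\sum_{\ell=3}^n\frac1{2\ell}\sum_{w}\val(w)\tr(ZB_{w_1}\cdots ZB_{w_\ell}).
\]
Here $w$ ranges over the sequences of $\ell$ species with directions, and $\val(w)$ is
the value of the corresponding cycle. The matrix $B_{w_i}$ is $B_j$ or
$B_j^{\mathsf T}$ according to the direction. The multilinear part of $\Phi_1$ in $z$
is the sum of $\omega(F)z^F$ over all cycles $F$ of links. Every set of minimum degree
at least two is, in a unique way, a vertex-disjoint union of cycles and a branching
set. So~\eqref{eq:network} and Lemma~\ref{lem:gauge} give
\begin{equation}\label{eq:loopseries}
 Y(\zeta)=\varphi\bigl(\e^{\Phi}\,\Xi_0\bigr),\qquad\Phi=\Phi_0+\Phi_1,\qquad
 \Xi_0=\sum_{F\text{ branching}}\omega(F)z^F,
\end{equation}
where $\varphi$ now acts on all $2n$ variables $\theta_u$ and $z_x$.

On $\Omega$, the trace above has modulus at most $n(8\eps)^\ell$. Its derivative in
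$z_x$ is a sum of $\ell$ diagonal entries, so it has modulus at most
$\ell(8\eps)^\ell$. By Lemma~\ref{lem:values}, $|\val(w)|\leq\Gamma^{O(\ell)}$ and
$|\partial_{\theta_v}\val(w)|\leq\Gamma^{O(\ell)}/n$. The $2$-cycles $\{f,f'\}$ through
a given site satisfy $\sum|b_fb_{f'}|=O(\eps)$. Together with
Lemma~\ref{lem:gauge}(ii), this shows that $|\Phi|/n$ and all first derivatives of
$\Phi$ are at most $\Gamma^{O(1)}\eps$. Thus, on $\Omega$,
\begin{equation}\label{eq:Phi}
 |\Phi|\leq\tfrac n{100},\qquad|\partial_{\theta_u}\Phi|\leq\tfrac1{10},\qquad
 |\partial_{z_x}\Phi|\leq\tfrac1{10}.
\end{equation}

\section{The branching terms}\label{sec:branching}

We now replace $\Xi_0$ by a function $\Xi$ which has the same effect
in~\eqref{eq:loopseries}, and prove that $\Xi$ is close to $1$.

\subsection{Cores and connectors}

A \emph{configuration} is a branching set $F$ with a species $j(f)$ for each $f\in F$.
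Its \emph{term} is its value multiplied by $z^F\prod_f\gamma_{j(f)}(f)$. Thus $\Xi_0$
is the sum of the terms of all configurations.

Consider the multigraph on $V(F)$ formed by the rigid links. Those of its components
which contain a branch vertex of $F$ are the \emph{cores}. A core may be a single
vertex. The remaining links split into paths, possibly closed, whose ends lie in cores
and whose inner vertices do not. These are the \emph{connectors}. The first and last
links of a connector are loose, and each line contains at most one connector. The
\emph{complexity} $c$ of the configuration is the number of connectors plus the number
of branch vertices. If $|F|=s\geq1$, then, by~\eqref{eq:lines},
\begin{equation}\label{eq:complexity}
 1\leq c\leq\min\{2s,5q(F)\}.
\end{equation}

Where a connector ends at a site $x$, the tensor of its last link has a factor $p_i$ at
$x$. We call this an \emph{end of kind $i$}, and we transfer the factor $p_i$ to the
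core containing $x$. The value of the configuration then becomes a product, with one
factor for each core and one for each connector. We call these factors their values.
By Lemma~\ref{lem:values}, a connector with $\ell$ links has value of modulus
$\e^{O(\ell)}$.

Since $\cN^{\Delta+1}=0$, we may discard all configurations in which, at some site of a
core, the rigid links and the ends of nonzero kind number more than $\Delta$ in total.
A core with no links then has value $O(1)$.

Consider a core with $\ell\geq1$ links and cycle rank $\beta$, and expand each factor
$\Lambda$. A nonzero summand corresponds to a locally injective homomorphism from the
core to $H$, and there are at most $n\Delta^\ell$ of these. A vertex mapped to $u$
contributes $\theta_u/n$ times a holomorphic function of modulus $O(1)$. This has two
consequences. First, the value of the core has modulus at most $n^\beta\e^{O(\ell)}$.
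Second, if the core is not isomorphic to a subgraph of $H$, then each summand is
divisible by some $\theta_u^2$, so the configuration contributes nothing
to~\eqref{eq:loopseries}. We discard these configurations too. All remaining cores
satisfy
\begin{equation}\label{eq:corerank}
 n^\beta\leq n^{\mu\ell}\leq\Gamma^\ell.
\end{equation}
Let $\Xi$ be the sum of the terms of the remaining configurations. We have
$Y(\zeta)=\varphi(\e^\Phi\Xi)$, and each remaining configuration with $s$ links has
value of modulus $\Gamma^{O(s)}$.

\begin{proposition}\label{prop:Xi}
We have $|\Xi-1|\leq\frac12$ on $\Omega_3$.
\end{proposition}

Together with~\eqref{eq:Phi} and Lemma~\ref{lem:zerofree}, this proves
Proposition~\ref{prop:disc}, and hence Theorem~\ref{thm:main}.

Fix a point $(\theta,z)\in\Omega_3$. Let $U_{s,c}$ be the sum of the terms with $s$
links and complexity $c$. Taking absolute values gives a constant $C_2$ such that
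\begin{align}
 |U_{s,c}|&\leq\Gamma^{C_2s}(n/s)^s&&\text{for all }s\geq1,\label{eq:abs1}\\
 |U_{s,c}|&\leq\Gamma^{C_2s}(s/n)^{c/10}&&\text{for }1\leq s<n.\label{eq:abs2}
\end{align}
For~\eqref{eq:abs1}, we use $\sum_f|b_f|\leq2n$, so that the sets of $s$ links have
total weight at most $(2n)^s/s!$. For~\eqref{eq:abs2}, we use thinness
and~\eqref{eq:complexity}. The remaining range requires cancellation.

\begin{lemma}\label{lem:signed}
If $1\leq s\leq\Gamma^{C_2+4}n$ and $\rho=\max\{1,n/s\}$, then
$|U_{s,c}|\leq\Gamma^{O(s)}\eps^{s/8}\rho^{(\Delta+1)c}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:Xi}]
We claim that $|U_{s,c}|\leq16^{-s}$. If $s>\Gamma^{C_2+4}n$, this follows
from~\eqref{eq:abs1}. If $\rho^{c/10}\geq\Gamma^{(C_2+4)s}$, then $s<n$ and it follows
from~\eqref{eq:abs2}. Otherwise $\rho^c\leq\Gamma^{O(s)}$, and it follows from
Lemma~\ref{lem:signed} and the choice of $C_0$. The empty configuration contributes
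$1$, so $|\Xi-1|\leq\sum_{s\geq1}2s\,16^{-s}<\frac12$.
\end{proof}

The rest of the section proves Lemma~\ref{lem:signed}. Fix $s$ and $c$.

\subsection{Separating the cores and connectors}

We use random variables to enforce all conditions on how cores and connectors meet.
A \emph{role} is one of the following:
\begin{enumerate}
\item \emph{pass};
\item \emph{end of kind $i$}, for $0\leq i\leq r$;
\item a \emph{core role}, which is a tuple $(k,n_1,\ldots,n_r)$ of nonnegative integers
with sum at most $\Delta$, either flagged or unflagged. It must be flagged if $k\geq3$.
\end{enumerate}
A multiset of roles is \emph{admissible} in two cases. The first is that it is a single
pass. The second is that it consists of one core role $(k,n_1,\ldots,n_r)$, exactly
$n_i$ ends of kind $i$ for each $i\geq1$, and some number $n_0$ of ends of kind $0$,
where $k+n_0+\cdots+n_r$ is at least $3$ if the core role is flagged and equals $2$
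otherwise.

There are $O(1)$ roles. For each site $x$, Lemma~\ref{lem:moments} gives random
variables $y_{x,\varrho}$ of modulus $O(1)$, indexed by the roles $\varrho$, with the
following property. The product over a nonempty multiset of roles has expectation $z_x$
if the multiset is admissible, and expectation $0$ otherwise. Choose these vectors
independently for different sites. Independently, give each link a variable $\eta_f$
with law $\nu_1$. Let $B_j^\eta$ be defined like $B_j$, with $\gamma_j(f)\eta_f$ in place
of $\gamma_j(f)$.

A \emph{shape} is a graph with at most $s$ edges, with a direction and a species on each
edge and a role at each vertex, of one of two forms.
\begin{enumerate}
\item A \emph{connector shape} is a path with at least one edge whose first and last
edges are loose. Its inner vertices are passes, and its two ends have the kinds
determined by the species. Its complexity is $1$.
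\item A \emph{core shape} is connected and isomorphic to a subgraph of $H$, and all its
edges are rigid. Each vertex has a core role whose first entry is its degree. Its
complexity is the number of flagged vertices, which must be at least $1$.
\end{enumerate}
A shape $\sigma$ has a number of edges $\ell(\sigma)$, a complexity $c(\sigma)$, and a
value $\val(\sigma)$. The value is defined as before, with the factor
$\prod_ip_i^{n_i}$ at each vertex of a core shape. Set
\[
 X_\sigma=\sum_{\pi\colon V(\sigma)\to V}\
 \prod_{uv\in E(\sigma)}(B^\eta_{j(uv)})_{\pi(u)\pi(v)}
 \prod_{u\in V(\sigma)}y_{\pi(u),\varrho(u)},
\]
where $\pi$ need not be injective. Summing over isomorphism classes of shapes, we claim
that
\begin{equation}\label{eq:gf}
 U_{s,c}=\E P,\quad\text{where}\quad
 P=[t_1^st_2^c]\exp\Bigl(\sum_\sigma
 t_1^{\ell(\sigma)}t_2^{c(\sigma)}\frac{\val(\sigma)X_\sigma}{|\Aut\sigma|}\Bigr).
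\end{equation}
Indeed, a term of $P$ places a family of shapes on sites and links. By~\eqref{eq:nu}, its
expectation vanishes if some link is used twice. It also vanishes unless the roles at
each touched site are admissible. If both conditions hold, then the union of the family
is one of the configurations in $\Xi$, the flagged vertices are its branch vertices, and
the placed shapes are precisely its cores and connectors. Conversely, each configuration
in $\Xi$ arises in this way. Automorphisms act freely on placements with distinct links,
and no placed shape is repeated, so each configuration is counted once.

The variables $\eta_f$ do little damage to the operator norms. Set
$\kappa=\max\{\eps,\max_j\|B_j^\eta\|\}$.

\begin{lemma}\label{lem:noise}
We have $\E\kappa^s\leq\e^{O(s)}\eps^{s/8}$.
\end{lemma}

\begin{proof}
Row and column sums show that $\kappa=O(1)$ always, and that $\|B_j^\eta\|=O(\eps)$ for
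the species with a factor $\eps$. For the others, $B_j^\eta=B_j+N$, where $N_{xy}$ is the
sum of $b_f(\eta_f-1)$ over the links from $x$ to $y$. Since $\sum_fb_f^2\leq3\eps n$,
Hoeffding's inequality and a union bound show that, with probability at least
$1-\exp(-n\eps^{-1/5})$,
\[
 |\mathbf 1_S^{\mathsf T}N\mathbf 1_T|\leq\eps^{3/8}n\quad\text{for all }S,T\subseteq V.
\]
Assume this, and set $M=\eps^{-1/8}$. Given unit vectors $u,v$, write $u=u'+u''$, where
$u''$ consists of the entries of modulus greater than $M/\sqrt n$. Split $v$ in the same
way. We have $|u'^{\mathsf T}Nv'|\leq16\frac{M^2}n\eps^{3/8}n=16\eps^{1/8}$. Also
$\|u''\|_1\leq\sqrt n/M$, and $|N|\leq3(B+2J/n)$ entrywise. Hence
$|u''^{\mathsf T}Nv|\leq3(\eps+2/M)$, and the same bound holds for $|u'^{\mathsf T}Nv''|$.
Thus $\kappa=O(\eps^{1/8})$. Finally, $s\leq\Gamma^{C_2+4}n$ and the choice of $C_0$ give
$\exp(-n\eps^{-1/5})\leq\eps^{s/8}$.
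\end{proof}

\subsection{Cancellation along trees}

If $\sigma$ is a connector shape, then $X_\sigma$ is the sum of the entries of a product of
diagonal matrices and matrices of norm at most $\kappa$. Therefore
\begin{equation}\label{eq:connector}
 |X_\sigma|\leq n\,\e^{O(\ell)}\kappa^\ell,\qquad\ell=\ell(\sigma).
\end{equation}
This argument fails for a tree, because a pointwise product of vectors is not controlled
by their $\ell_2$-norms. To repair it, we use the fact that two branch vertices cannot
occupy the same site. This allows us to damp the few sites at which a side branch is
large.

A \emph{limb} is a rooted tree with at most $s$ edges and maximum degree at most $\Delta$,
whose root has degree one. Each edge has a direction and a species. Each vertex other than
the root has a core role, and may also be \emph{pinned} to a specified site. The
\emph{leaves} are the vertices with no children. Each child of a vertex $v$ determines a
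limb rooted at $v$.

A \emph{fork} is a vertex with at least two children. At a fork, call one limb with the
most leaves \emph{heavy}, and call the others \emph{light}. The \emph{order} of the fork is
$\lfloor\log_2k\rfloor$, where $k$ is the largest number of leaves in a light limb. Let
$\cL_i$ be the set of limbs with fewer than $2^{i+1}$ leaves, up to isomorphism. The light
limbs at a fork of order $i$ belong to $\cL_i$, and all forks of a limb in $\cL_i$ have
order less than $i$. A fork of order at least $i$ has two limbs with at least $2^i$ leaves
each. So a limb with $\ell$ edges has at most $\ell/2^i$ such forks, and hence
\begin{equation}\label{eq:orders}
 \sum_{v\text{ a fork}}(\operatorname{order}(v)+1)\leq2\ell.
\end{equation}

For each core shape with at least one edge, fix a spanning tree and root it at a vertex of
degree one in that tree. All its forks are flagged. Give each site an independent label
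$\iota_x\geq0$ with $\Pr(\iota_x=i)=2^{-i-1}$, and a new complex variable $\xi_x$. In the
definition of $X_\sigma$, whenever a fork of order $i$ is placed at $x$, insert the factor
\[
 \chi_{x,i}=2^{i+1}\mathbf 1[\iota_x=i]\,\xi_x.
\]
Write $\tilde X_\sigma$ and $\tilde P$ for the results. Applying $\varphi$ in the variables
$\xi_x$ removes the terms with two forks at one site. Such terms have expectation zero
anyway, since they have two core roles at one site. In all other terms the inserted factors
average to $1$. Thus
\begin{equation}\label{eq:tilde}
 U_{s,c}=\E_{\eta,y,\iota}\,\varphi_\xi(\tilde P).
\end{equation}

Fix $\eta$, $y$, and $\iota$. For a limb $\sigma$, define $f_\sigma(x)$ by the same sum as
$\tilde X_\sigma$, with the root placed at $x$, each pinned vertex placed at its pin, and no
factor $y$ for the root. Set $M_i=2^i\sqrt\rho$. For a large constant $C_3$, define
\[
 w(\sigma)=(C_3\kappa)^{\ell(\sigma)}\prod_{v\text{ a fork}}
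 2^{\operatorname{order}(v)+1}M_{\operatorname{order}(v)}^\Delta,\qquad
 g_i(x)^2=\sum_{\sigma\in\cL_i}\frac{|f_\sigma(x)|^2}{w(\sigma)^2},
\]
and
\[
 a_x=\max\bigl\{1,\ g_{\iota_x}(x)/M_{\iota_x}\bigr\}^\Delta.
\]
The number $a_x$ depends only on the variables $\xi_{x'}$ with $\iota_{x'}<\iota_x$. We may
therefore form an iterated integral in which $\xi_x$ is integrated against $\nu_{a_x}$,
with the sites of smaller label on the outside. By~\eqref{eq:nu}, each integration acts on
a polynomial in $\xi_x$ as $\varphi$ does, whatever the value of $a_x$. So this integral
computes $\varphi_\xi(\tilde P)$. Call $\xi$ \emph{damped} if $|\xi_x|=2/a_x$ for all $x$.
Since $\nu_a$ has total variation at most $a$,
\begin{equation}\label{eq:damped}
 |\varphi_\xi(\tilde P)|\leq\sup_{\xi\text{ damped}}|\tilde P|\prod_xa_x.
\end{equation}

\begin{lemma}\label{lem:limbs}
If $\xi$ is damped, then $\sum_xg_i(x)^2\leq n$ for all $i$.
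\end{lemma}

\begin{proof}
Let $\sigma\in\cL_i$, and let $v$ be the child of its root. The vector $f_\sigma$ is
obtained by applying some $B_j^\eta$, or its transpose, to the vector
$x\mapsto y_{x,\varrho(v)}\,\mathbf 1_{\rm pin}(x)\,h(x)$. Here $\mathbf 1_{\rm pin}$ is the
indicator of the pin of $v$, or is identically $1$ if $v$ is not pinned. The function $h$
has one of three forms.
\begin{enumerate}
\item If $v$ is a leaf, then $h=1$.
\item If $v$ has one child, then $h=f_{\sigma'}$ for some $\sigma'\in\cL_i$.
\item If $v$ is a fork of order $i'$, then
$h(x)=\chi_{x,i'}f_{\sigma'}(x)\prod_{\sigma''}f_{\sigma''}(x)$. Here $\sigma'\in\cL_i$ is
heavy, and the product is over at most $\Delta$ light limbs $\sigma''\in\cL_{i'}$.
\end{enumerate}
Divide $h$ by $w(\sigma)/(C_3\kappa)$, and sum its squared modulus at $x$ over all choices
of the limbs at $v$. In case~(iii), only $i'=\iota_x$ contributes. For this $i'$, the sum is
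at most
\[
 1+g_i(x)^2+g_i(x)^2\,\frac{|\xi_x|^2}{M_{i'}^{2\Delta}}\sum_{k=1}^\Delta g_{i'}(x)^{2k}
 \leq1+(1+4\Delta)g_i(x)^2,
\]
since $|\xi_x|/M_{i'}^\Delta=2/\max\{M_{i'},g_{i'}(x)\}^\Delta$ and $M_{i'}\geq1$. The sum of
$\mathbf 1_{\rm pin}(x)^2$ over all choices of pin, including no pin, is $2$. There are $O(1)$
choices for the species, the direction, and the role. As $\|B_j^\eta\|\leq\kappa$, we obtain
\[
 \sum_xg_i(x)^2\leq\frac{O(1)}{C_3^2}\Bigl(n+(1+4\Delta)\sum_xg_i(x)^2\Bigr).
\]
The sums are finite, so the lemma follows when $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:signed}]
Let $\xi$ be damped. Since $\max\{1,t\}\leq\exp(t^2)$ and $n/\rho\leq s$,
Lemma~\ref{lem:limbs} gives
\begin{equation}\label{eq:variation}
 \prod_xa_x\leq\exp\Bigl(\Delta\sum_{i\geq0}\frac n{M_i^2}\Bigr)\leq\e^{2\Delta s}.
\end{equation}
The same lemma gives $\|f_\sigma\|_2\leq\sqrt n\,w(\sigma)$ for every limb $\sigma$.

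Let $\sigma$ be a core shape with $\ell\geq1$ edges and cycle rank $\beta$. Fix the positions
of the ends of the $\beta$ edges outside its spanning tree. There are at most $n^{2\beta}$
choices, and each of these edges then contributes a matrix entry of modulus at most $\kappa$.
What remains is a limb $\sigma'$ with $\ell-\beta$ edges and at most $c(\sigma)$ forks, summed
over the position of its root. By Cauchy--Schwarz, this sum is $O(n\,w(\sigma'))$.
Using~\eqref{eq:orders} and~\eqref{eq:corerank}, we get
\[
 |\tilde X_\sigma|\leq n\,\Gamma^{O(\ell)}\kappa^\ell\rho^{\Delta c(\sigma)}.
\]
By~\eqref{eq:connector}, this also holds for connector shapes.

There are $\Gamma^{O(\ell)}$ shapes with $\ell\geq1$ edges. Indeed, a core shape is determined
by a tree, at most $\mu\ell$ further edges with at most $n^2$ choices each, and $O(1)$ choices
of label for each vertex and edge. Each of these shapes has value of modulus
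$\Gamma^{O(\ell)}$. There are $O(1)$ shapes with no edges, and each satisfies
$|\val(\sigma)X_\sigma|=O(n)$.

Set $t_1=1/(\Gamma^{C_4}\kappa)$ for a large constant $C_4$, and $t_2=\rho^{-\Delta-1}$. Since
$c(\sigma)\geq1$ for all shapes,
\[
 \sum_\sigma t_1^{\ell(\sigma)}t_2^{c(\sigma)}|\val(\sigma)\tilde X_\sigma|=O(n/\rho)=O(s).
\]
By the definition of $P$ in~\eqref{eq:gf}, it follows that
$|\tilde P|\leq t_1^{-s}t_2^{-c}\e^{O(s)}=\Gamma^{O(s)}\kappa^s\rho^{(\Delta+1)c}$. Now
\eqref{eq:tilde}, \eqref{eq:damped}, \eqref{eq:variation}, and Lemma~\ref{lem:noise} give the
required bound on $U_{s,c}$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Theorem~\ref{thm:cycles} places no restriction on the degree, but it requires strong
expansion. It therefore does not contain Taylor's theorem, in which the expansion may be
weak. A common generalization would say that, for all $\gamma>0$, every regular digraph of
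sufficiently large degree $d$ with $\lambda\leq(1-\gamma)d$ contains every orientation of a
Hamilton cycle. For undirected Hamilton cycles and polylogarithmic degree, results of this
kind were proved by Brada\v c and Janzer~\cite{BJ} and by M\"uyesser~\cite{Muy}. Our argument
loses a constant factor for each link, so it cannot reach $\lambda$ close to $d$ as it stands.
We have also not treated prescribed endvertices, as in the connectivity and linkage theorems
of~\cite{DeB}.

The proof is not algorithmic. It shows that a count is positive, but embedding part of $H$
destroys the regularity which Lemma~\ref{lem:gauge} needs. We do not know whether a prescribed
orientation of a Hamilton cycle can be found in polynomial time in an expander of constant
degree.

Finally, we have made no effort to control $C$ in Theorem~\ref{thm:main}. It would be
interesting to know whether the power of $n^{\mu(H)}$ can be taken independent of $\Delta$, and
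what the best power is for cycle factors.

\begin{thebibliography}{99}
\small

\bibitem{AKS} N. Alon, M. Krivelevich, and B. Sudakov, Embedding nearly-spanning bounded
degree trees, \emph{Combinatorica} 27 (2007), 629--644.

\bibitem{Bar} A. Barvinok, \emph{Combinatorics and Complexity of Partition Functions},
Springer, 2016.

\bibitem{BFK} I. Benjamini, M. Fr\k{a}czyk, and G. Kun, Expander spanning subgraphs with large
girth, arXiv:2012.15502.

\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap,
\emph{Combinatorica} 26 (2006), 495--519.

\bibitem{BJ} D. Brada\v c and O. Janzer, Hamiltonicity of regular sublinear expanders,
arXiv:2605.15043.

\bibitem{CC} M. Chertkov and V. Chernyak, Loop series for discrete statistical models on
graphs, \emph{J. Stat. Mech.} (2006), P06009.

\bibitem{DeB} L. DeBiasio, Inheritance of expansion and oriented Hamilton cycles in robust
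expanders: a regularity-free proof, arXiv:2610.09072.

\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy, and
B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{EH} C. Earle and R. Hamilton, A fixed point theorem for holomorphic mappings,
\emph{Proc. Sympos. Pure Math.} 16 (1970), 61--65.

\bibitem{EMM} S. Eberhard, F. Manners, and R. Mrazovi\'c, Transversals in quasirandom Latin
squares, \emph{Proc. Lond. Math. Soc.} 127 (2023).

\bibitem{HSS} B. Haeupler, B. Saha, and A. Srinivasan, New constructive aspects of the
Lov\'asz local lemma, \emph{J. ACM} 58 (2011), Article 28.

\bibitem{HT} R. H\"aggkvist and A. Thomason, Oriented Hamilton cycles in oriented graphs, in
\emph{Combinatorics, Geometry and Probability}, Cambridge University Press, 1997, 339--353.

\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser, and M. Pavez-Sign\'e, Spanning trees in
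pseudorandom graphs via sorting networks, arXiv:2311.03185.

\bibitem{Kelly} L. Kelly, Arbitrary orientations of Hamilton cycles in oriented graphs,
\emph{Electron. J. Combin.} 18 (2011).

\bibitem{KMP} T. Kelly, A. M\"uyesser, and A. Pokrovskiy, Optimal spread for spanning
subgraphs of Dirac hypergraphs, \emph{J. Combin. Theory Ser. B} 169 (2024).

\bibitem{Kun} G. Kun, Expanders have a spanning Lipschitz subgraph with large girth,
arXiv:1303.4982.

\bibitem{KLS} R. Kyng, K. Luh, and Z. Song, Four deviations suffice for rank 1 matrices,
\emph{Adv. Math.} 375 (2020); arXiv:1901.06731.

\bibitem{LPP} H. Lee, M. Pavez-Sign\'e, and T. Petrov, Spanning clique subdivisions in
pseudorandom graphs, arXiv:2504.01642.

\bibitem{LWYY} J. Liu, C. Wang, Y. Yin, and Y. Yu, Phase transitions via complex extensions
of Markov chains, \emph{Proc. STOC} 2025.

\bibitem{LP} A. Lo and V. Patel, Hamilton cycles in sparse robustly expanding digraphs,
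arXiv:1507.04472.

\bibitem{MSS} A. Marcus, D. Spielman, and N. Srivastava, Interlacing families II: mixed
characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015),
327--350.

\bibitem{Mon} R. Montgomery, Spanning cycles in random directed graphs, \emph{Random
Structures Algorithms} 65 (2024).

\bibitem{Morris} P. Morris, Clique factors in pseudorandom graphs, \emph{J. Eur. Math. Soc.}
27 (2025).

\bibitem{Muy} A. M\"uyesser, Hamiltonicity of mildly pseudorandom regular graphs,
arXiv:2609.35766.

\bibitem{Taylor} A. Taylor, The regularity method for graphs and digraphs, arXiv:1406.6531.

\end{thebibliography}

\end{document}
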